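\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ai}{\textup{Ai}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bQ}{\mathbf{Q}}

\begin{document}

\title{Overcrowding asymptotics for geodesics in the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $k$ disjoint geodesics of the directed landscape cross unit time between two intervals of length $\eps\le k^{1/3}$ with probability $(\eps/k^{1/3})^{(k^2-1)/2}e^{\mathcal O(k^2)}$. For fixed intervals, the number of disjoint geodesics therefore has the tail $e^{-\frac16k^2\log k+\mathcal O(k^2)}$. For fixed $k$, the exponent $(k^2-1)/2$ in Hammond's upper bound is sharp, as he conjectured.
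\end{abstract}

\section{Introduction}

The directed landscape $\LL(x,s;y,t)$, $s<t$, is the random continuous function constructed in \cite{DOV} as the scaling limit of Brownian last passage percolation. The length of a continuous path $\pi:[s,t]\to\R$ is the infimum of
\[
\sum_i\LL(\pi(t_{i-1}),t_{i-1};\pi(t_i),t_i)
\]
over partitions of $[s,t]$. The path is a geodesic if its length equals $\LL(\pi(s),s;\pi(t),t)$. Geodesics exist between all pairs of points, and those with nearby endpoints tend to merge.

We are interested in the probability that many of them fail to merge. Let $N(\eps)$ be the largest number of pairwise disjoint geodesics from $[0,\eps]\times\{0\}$ to $[0,\eps]\times\{1\}$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $k\ge2$ and $0<\eps\le k^{1/3}$,
\begin{align}\label{main}
e^{-Ck^2}\left(\frac{\eps}{k^{1/3}}\right)^{\frac{k^2-1}{2}}\le P(N(\eps)\ge k)\le e^{Ck^2}\left(\frac{\eps}{k^{1/3}}\right)^{\frac{k^2-1}{2}}.
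\end{align}
\end{theorem}

For fixed $k$ the probability is thus comparable to $\eps^{(k^2-1)/2}$ as $\eps\to0$. For fixed $\eps$ and $k\to\infty$ we get
\[
P(N(\eps)\ge k)=e^{-\frac16k^2\log k+\mathcal O(k^2)}.
\]

The first regime was studied by Hammond \cite{Ham}. He proved the upper bound $\eps^{(k^2-1)/2+o(1)}$ in Brownian last passage percolation and conjectured that the exponent is sharp. His bound was carried over to the directed landscape in \cite{BaGH}, and the matching exponent for $k=2$ was obtained in \cite{BGH}. Exceptional configurations of geodesics were later classified by Dauvergne \cite{D27}. We are not aware of a previous matching lower bound for general $k$. Ours is proved in Brownian last passage percolation with sufficiently many lines, so it also confirms the exponent in the model where it was conjectured.

The second regime arose in the work of Basu, Hoffman and Sly \cite{BHS} on bigeodesics. They proved the tail bound $e^{-ck^{1/4}}$ for exponential last passage percolation. The estimates of \cite{BGHH} on the total weight of $k$ disjoint paths point to a decay at least as fast as $e^{-ck^2}$. To our knowledge the true order $k^2\log k$ and the constant $1/6$ are new.

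Our result resembles overcrowding estimates for eigenvalues. Holcomb and Valk\'o \cite{HV} showed that the $\textup{Sine}_\beta$ process has $n$ points in an interval of length $\lambda$ with probability $e^{-\frac\beta2n^2\log(n/\lambda)}$, to leading order in the exponent. They place the points one at a time. This gives a recursion in which the $n$th point costs about $(\lambda/n)^{\beta n}$. We set up a recursion of similar form for the Airy point process, using its determinantal structure, and then pass from points to geodesics. The top $k$ Airy points normally fill a window of length $k^{2/3}$. We will see that $k$ disjoint geodesics correspond to squeezing them into a window of length $\sqrt{k\eps}$. The expression in (\ref{main}) is the ratio of these two lengths, raised to the power $k^2-1$. The idea that disjoint geodesics force the Airy lines close together is due to Hammond \cite{Ham}.

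\bigskip

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line. We write $h(x)=\prod_{i<j}(x_i-x_j)$, and we often use $\prod_{j<k}j!=k^{k^2/2}e^{\mathcal O(k^2)}$.

For continuous functions $f_1,\dots,f_n$ and $m\ge\ell$, a path from $(x,m)$ to $(y,\ell)$ is a sequence $x=s_m\le s_{m-1}\le\dots\le s_{\ell-1}=y$. It occupies line $i$ during $[s_i,s_{i-1}]$ and has weight $\sum_{i=\ell}^m(f_i(s_{i-1})-f_i(s_i))$. The maximal weight is denoted by $f[(x,m)\to(y,\ell)]$. For nondecreasing $\bx,\by\in\R^r$, let $f[(\bx,n)\to(\by,1)]$ be the maximal total weight of $r$ disjoint paths from $(x_i,n)$ to $(y_i,1)$. Here disjoint means that the paths are strictly ordered at all but finitely many common times. We write $x^r=(x,\dots,x)\in\R^r$.

Let $B_1,\dots,B_n$ be independent standard Brownian motions. Their melon $W$ is defined by
\[
W_1(s)+\dots+W_r(s)=B[(0^r,n)\to(s^r,1)].
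\]
Set $t=n^{1/3}$ and
\[
S_n(\bx;\by)=B[(\bx,n)\to(t^r+\by,1)]-2rt^2-t\sum_{i=1}^r(y_i-x_i),
\]
where $t^r$ again denotes the constant vector. We rely on the following results.

\begin{theorem}[\cite{OY,DOV,DZ}]\label{thm:rsk}
\begin{enumerate}[(i)]
\item $W$ is Dyson Brownian motion: $n$ Brownian motions started at $0$ and conditioned never to collide.
\item $W[(\bx,n)\to(\by,1)]=B[(\bx,n)\to(\by,1)]$ for all endpoints with nonnegative coordinates.
\item $S_n$ converges in law, locally uniformly and jointly in $r$, to a function $S$. The value $S(\bx;\by)$ is the supremum of the total $\LL$-length of $r$ paths from $(x_i/2,0)$ to $(y_i/2,1)$ that are disjoint at times in $(0,1)$.
\end{enumerate}
\end{theorem}

The factor $1/2$ lets us work with Brownian motions of variance one. It suffices to prove (\ref{main}) with $N(\eps/2)$ in place of $N(\eps)$. Indeed, the remaining range then follows by monotonicity and by increasing $C$.

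The functions $W_i(t+s)-2t^2-ts$ converge in law, locally uniformly, to the parabolic Airy line ensemble $\cA_1>\cA_2>\cdots$, see \cite{CH}. The ensemble $U_i(s)=\cA_i(s)+s^2/4$ is stationary. The points $a_i=U_i(0)$ form the Airy point process, which is determinantal with kernel
\[
K(x,y)=\int_0^\infty\Ai(x+r)\Ai(y+r)\,dr .
\]
The next proposition lists the known properties of $S$ that we need. The first two pass to the limit from $S_n$, see \cite{DZ}. The third follows from the symmetries of $\LL$ in \cite{DOV,DV}, and the fourth from Corollary 10.7 of \cite{DOV}.

\begin{proposition}\label{prop:S}
\begin{enumerate}[(i)]
\item If $\bx\le\bx'$ and $\by\le\by'$ coordinatewise, then
$S(\bx;\by)+S(\bx';\by')\ge S(\bx;\by')+S(\bx';\by)$.
\item Fix $x$ and define $A^x$ by $\sum_{i\le r}A^x_i(y)=S(x^r;y^r)$. Then $A^x$ has the law of $\cA(\cdot-x)$. For $\by\ge0$, the difference $S(x^r;\by)-S(x^r;0^r)$ is the maximal total weight in $A^x$ of $r$ disjoint paths from $(0,i)$ to $(y_i,1)$, $1\le i\le r$.
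\item The processes $S(\bx;\by)$ and $S(\by;\bx)$ have the same law.
\item There is an a.s.\ finite $Z$ with $S(x;y)\le Z\log^2(2+|x|+|y|)$ for all $x,y\in\R$.
\end{enumerate}
\end{proposition}

To construct disjoint geodesics we must control both endpoints at once. The following lemma does this with a single line ensemble. It rests on an identity from \cite{DOV}. For related resampling arguments see \cite{D27}.

\begin{lemma}\label{lem:two}
There is a process $X=(X_1,\dots,X_n)$ on $[-t,\infty)$ with the law of $W(t+s)-2t^2-ts$ such that, with $X^-(s)=X(-s)$,
\begin{align}\label{two}
S_n(x;y)=\max_{1\le m\le n}\Big(X_m(0)+X^-[(0,m)\to(x,1)]+X[(0,m)\to(y,1)]\Big)
\end{align}
for all $0\le x\le t$ and $y\ge0$. Moreover $S_n(0;y)=X_1(y)$ and $S_n(x;0)=X_1(-x)$.
\end{lemma}

\begin{proof}
Let $W^*$ be the melon of the functions $B_{n+1-i}(t)-B_{n+1-i}(t-s)$, $s\in[0,t]$. Reversing paths shows that
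\[
\sum_{i\le r}W^*_i(t-x)=B[(x^r,n)\to(t^r,1)].
\]
Hence $W^*(t)=W(t)$, and by Theorem \ref{thm:rsk}(ii) the process $W^*$ is a function of $W|_{[0,t]}$. Both $W$ and $W^*$ are Dyson Brownian motions, and $W$ is Markov. So following $W^*$ up to time $t$ and $W$ afterwards gives another Dyson Brownian motion. Let $X(s)$ be its value at time $t+s$, minus $2t^2+ts$. The last sentence of the lemma is then immediate.

Lemma 5.3 of \cite{DOV}, written in terms of $W^-(s)=W^*(t-s)$, states that
\[
W[(x,n)\to(t,m)]=W_m(t)+W^-[(0,m)\to(x,1)].
\]
Splitting a path in $W$ from $(x,n)$ to $(t+y,1)$ at time $t$ now gives (\ref{two}).
\end{proof}

The recursion reads as follows. Let $\rho_j=\det[K(x_i,x_l)]_{i,l\le j}$ be the $j$-point function of the Airy point process, with $\rho_0=1$.

\begin{lemma}\label{lem:rec}
For $1\le j\le k$ and $x_1>\dots>x_j$,
\begin{align}\label{rec}
\rho_j(x_1,\dots,x_j)\le\rho_{j-1}(x_1,\dots,x_{j-1})\,\frac{e^kk^{2(j-1)/3}}{(j-1)!^2}\,e^{-2k^{1/3}x_j}\prod_{i<j}(x_i-x_j)^2.
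\end{align}
\end{lemma}

\begin{proof}
Put $v(x)=\Ai(x+\cdot)\in L^2(0,\infty)$. Since $\rho_j$ is a Gram determinant, $\rho_j/\rho_{j-1}$ is the squared distance of $v(x_j)$ from the span of $v(x_1),\dots,v(x_{j-1})$. By Lagrange interpolation, this distance is at most
\[
\frac{1}{(j-1)!}\prod_{i<j}(x_i-x_j)\,\sup_{x\ge x_j}\|v^{(j-1)}(x)\|.
\]
Let $b=k^{1/3}$ and $l\le k$. Apply Plancherel's identity to $\Ai(r)=\frac1{2\pi}\int_{\R+ib}e^{iw^3/3+irw}dw$. Since $(\xi^2+b^2)^l\le b^{2l}e^{b\xi^2}$, we get
\[
\int_\R e^{2br}\Ai^{(l)}(r)^2dr=\frac1{2\pi}\int_\R(\xi^2+b^2)^le^{2b^3/3-2b\xi^2}d\xi\le k^{2l/3}e^k.
\]
Therefore $\|v^{(l)}(x)\|^2\le k^{2l/3}e^ke^{-2bx}$, and (\ref{rec}) follows.
\end{proof}

Section 2 uses this recursion to bound the probability that the top Airy points are close together, and compares the top Airy lines with independent Brownian motions. Sections 3 and 4 prove the two halves of Theorem \ref{thm:main}.

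\section{Estimates for the Airy line ensemble}

We measure the spread of $x\in\R^k$ by
\begin{align}\label{Gamma}
\Gamma(x)=\sum_{i\le\lfloor k/2\rfloor}x_i+\sum_{i\le\lceil k/2\rceil}x_i-\sum_{i\le k}x_i.
\end{align}
This does not change if a constant is added to all coordinates. For $x_1\ge\dots\ge x_k$ it equals $\sum_i|x_i-x_{\lceil k/2\rceil}|$. From now on $U=(U_1,\dots,U_k)$ and $a=U(0)$.

\begin{proposition}\label{prop:crowd}
For $k\ge2$, $u>0$ and $0\le\theta\le k^{1/3}$,
\begin{align}\label{crowd}
E\left[e^{-\theta\sum_{i\le k}a_i}\,\ind(\Gamma(a)<u)\right]\le e^{Ck^2+3k^{1/3}u}\left(\frac{u}{k^{5/3}}\right)^{k^2-1}.
\end{align}
\end{proposition}

The second estimate is in the spirit of the density bounds of \cite{DW}. For our purposes it matters that there is no multiplicative constant depending on $k$.

\begin{proposition}\label{prop:CS}
Let $\eps>0$. Let $g$ on $\R^k$ and $F$ on $C([0,\eps],\R^k)$ be nonnegative and lower semicontinuous, and let $\mathbf B$ be a standard Brownian motion in $\R^k$. Then
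\begin{align}\label{CS}
E\left[g(U(0))\,g(U(\eps))\,F(U-U(0))\,e^{\frac12\int_0^\eps\sum_{i\le k}U_i(s)ds}\right]\le E[g(a)^2]\,E[F(\mathbf B)].
\end{align}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:crowd}}

We first control the location of the points.

\begin{lemma}\label{lem:tail}
If $k\ge1$ and $s\ge Ck^{2/3}$, then $P(a_{k+1}\le-s)\le e^{-cs^3}$.
\end{lemma}

\begin{proof}
By \cite{RRV}, the numbers $-a_1<-a_2<\cdots$ can be realized as the min-max values of the quadratic form
\[
\int_0^\infty(f'^2+xf^2)\,dx+\sqrt2\int_0^\infty f^2dB,\qquad f(0)=0,
\]
where $B$ is a Brownian motion. Choose $M=\lfloor s^{3/2}/8\pi\rfloor$ disjoint intervals of length $2\pi/\sqrt s$ in $[0,s/4]$. Test the form on the normalized Dirichlet ground state of each interval. The first integral is at most $s/2$. The stochastic terms are independent centered Gaussians of variance at most $\sqrt s$.

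If $k+1$ of these terms are less than $s/2$, then $a_{k+1}>-s$. Hence
\[
P(a_{k+1}\le-s)\le2^Me^{-(M-k)s^{3/2}/8}.
\]
This is at most $e^{-cs^3}$ when $s\ge Ck^{2/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crowd}]
Iterating (\ref{rec}) gives, for $x_1>\dots>x_k$,
\begin{align}\label{rho}
\rho_k(x)\le e^{Ck^2}k^{-2k^2/3}\,h(x)^2\,e^{-2k^{1/3}\sum_ix_i}.
\end{align}
Let $p$ be the density of $a$, and put $z=x_{\lceil k/2\rceil}$. We claim that
\begin{align}\label{palm}
p(x)\le\rho_k(x)\,P(a_{k+1}\le z).
\end{align}
The ratio $p(x)/\rho_k(x)$ is the probability that $(x_k,\infty)$ is empty under the reduced Palm measure at $x$. It is at most the probability that $J=(z,\infty)$ is empty under that measure. The Palm measure is determinantal, and its kernel is $K$ minus a positive operator of rank at most $k$, see \cite{ST}.

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $K$ on $J$. By interlacing, $p(x)/\rho_k(x)\le\prod_{j>k}(1-\lambda_j)$. The number of Airy points in $J$ is distributed as a sum of independent Bernoulli variables with means $\lambda_j$, see \cite{AGZ}. The product is therefore at most the probability that this number is at most $k$, which proves (\ref{palm}).

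Now put $y_i=x_i-z$. If $\Gamma(x)<u$, then $\sum_i|y_i|<u$ and $\sum_ix_i\ge kz-u$. The inequality of arithmetic and geometric means gives
\[
h(x)\le\prod_{i<j}(|y_i|+|y_j|)\le(2u/k)^{k(k-1)/2}.
\]
The $k-1$ free coordinates of $y$ range over a set of volume at most $(2u)^{k-1}$. By (\ref{rho}) and (\ref{palm}), the left side of (\ref{crowd}) is at most
\[
e^{Ck^2+3k^{1/3}u}\,k^{-2k^2/3}\,(2u/k)^{k(k-1)}(2u)^{k-1}\int_\R e^{-(2k^{1/3}+\theta)kz}P(a_{k+1}\le z)\,dz.
\]
The integral is at most $e^{Ck^2}$ by Lemma \ref{lem:tail}. Collecting the powers of $u$ and $k$ gives (\ref{crowd}).
\end{proof}

\subsection{Proof of Proposition \ref{prop:CS}}

\begin{proof}
By monotone convergence we may assume that $g$ and $F$ are bounded and continuous. We prove an inequality for $W$ on $[t,t']$, where $t'=t+\eps$, and then let $n\to\infty$.

The reference measure on paths will be Lebesgue measure for the initial point times Wiener measure for the increments. With respect to it, $W|_{[t,t']}$ has density
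\[
Z_{n,t}^{-1}\,h(W(t))\,h(W(t'))\,e^{-|W(t)|^2/2t}\,\ind(W_1>\dots>W_n\text{ on }[t,t']),
\]
where $Z_{n,t}=Z_{n,1}t^{n^2/2}$. Integrate out the bottom $n-k$ lines. Let $\mu$ be a Dyson Brownian motion with $n-k$ lines, and put
\[
\Pi_\tau(x)=\ind(\mu_1(\tau)<x_k)\prod_{i\le k}\prod_{j\le n-k}(x_i-\mu_j(\tau)),\qquad r_\tau=\frac{Z_{n-k,\tau}}{Z_{n,\tau}}=r_1\tau^{-k(2n-k)/2}.
\]
The density of the top $k$ lines at an ordered path $\gamma$ is then at most
\[
r_t\,h(\gamma(t))\,h(\gamma(t'))\,e^{-|\gamma(t)|^2/2t}\,E\big[\Pi_t(\gamma(t))\,\Pi_{t'}(\gamma(t'))\big].
\]
Their density at a single time $\tau$ is exactly $p_\tau(x)=r_\tau h(x)^2e^{-|x|^2/2\tau}E[\Pi_\tau(x)^2]$. By the Cauchy--Schwarz inequality, the path density is at most
\begin{align}\label{dens}
\sqrt{p_t(\gamma(t))\,p_{t'}(\gamma(t'))}\;(t'/t)^{k(2n-k)/4}\exp\left(\frac{|\gamma(t')|^2}{4t'}-\frac{|\gamma(t)|^2}{4t}\right).
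\end{align}

Write $\gamma_i=\psi+w_i$ with $\psi(\tau)=2\sqrt{n\tau}$, so that $\gamma_i^2/4\tau=n+\psi'w_i+w_i^2/4\tau$. By the Cameron--Martin formula, passing from $\gamma$ to $w$ multiplies the density by
\[
\exp\Big(-\sum_i\int\psi'dw_i-\frac k2\int\psi'^2\Big)=(t'/t)^{-kn/2}\exp\Big(-\sum_i\big[\psi'w_i\big]_t^{t'}+\sum_i\int_t^{t'}\psi''w_i\Big).
\]
Let $\tilde p_\tau$ be the density of $w(\tau)$. Using $(t'/t)^{-k^2/4}\le1$, we see that the density of $w$ is at most
\[
\sqrt{\tilde p_t(w(t))\,\tilde p_{t'}(w(t'))}\;e^{I_n(w)},\qquad I_n(w)=\sum_i\Big(\Big[\frac{w_i^2}{4\tau}\Big]_t^{t'}+\int_t^{t'}\psi''w_i\Big).
\]
Fix the increments of $w$ and apply the Cauchy--Schwarz inequality to the integral over $w(t)$. This yields
\[
E\left[g(w(t))g(w(t'))F\big(w(t+\cdot)-w(t)\big)e^{-I_n(w)}\right]\le\sqrt{E[g(w(t))^2]\,E[g(w(t'))^2]}\;E[F(\mathbf B)].
\]
As $n\to\infty$, the process $w(t+\cdot)$ converges in law to $U$. Since $t=n^{1/3}$, we also have $\psi''\to-1/2$ uniformly on $[t,t']$. Fatou's lemma and the stationarity of $U$ give (\ref{CS}).
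\end{proof}

\section{Proof of the lower bound in Theorem \ref{thm:main}}

We use a simple criterion. If geodesics from $x$ to $x$ and from $x'$ to $x'$ meet, then exchanging their second parts shows that $S(x;x')+S(x';x)\ge S(x;x)+S(x';x')$. It is therefore enough to find $x_1<\dots<x_k$ in $[0,\eps]$ for which the reverse inequality holds strictly for each consecutive pair. The geodesics from $x_j$ to $x_j$ are then ordered and disjoint.

We achieve this by making the top $k$ lines in (\ref{two}) follow a prescribed pattern. For functions $\xi_1,\dots,\xi_k$, let $g_\ell=\xi_\ell-\xi_{\ell+1}$ be the gaps and put
\[
G_m(y)=\min\Big\{\sum_{\ell<m}g_\ell(s_\ell):0\le s_{m-1}\le\dots\le s_1\le y\Big\},\qquad G_1=0.
\]
Rearranging the weight of a path shows that
\begin{align}\label{gapform}
\xi[(0,m)\to(y,1)]=\xi_1(y)-\xi_m(0)-G_m(y).
\end{align}
The proof of the next lemma is postponed to the end of the section.

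\begin{lemma}\label{lem:pattern}
Let $\eta=1/200$. Let $\xi_1,\dots,\xi_k$ be independent standard Brownian motions on $[0,2k]$ with $|\xi_\ell(0)+3\ell/2|\le\eta/2$. With probability at least $e^{-Ck^2}$ the following hold.
\begin{enumerate}[(a)]
\item On $[0,2k]$ we have $\xi_1>\dots>\xi_k$ and $-\eta\le\xi_\ell+3\ell/2\le3/2$. Moreover $|\xi_\ell(2k)+3\ell/2|\le\eta/2$.
\item For $1\le j,m\le k$,
\begin{align*}
G_j(2j-1)&\le\tfrac12(j-1)+2\eta,\\
G_m(2j-1)&\ge\tfrac12(m-1)+(m-j)^+-6\eta(1+|m-j|).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Set
\[
T=2k^{1/3},\qquad H=C_0k^{2/3},\qquad\delta=\sqrt{\eps/2k},\qquad x_j=(2j-1)\delta^2,
\]
where $C_0\ge2$ is a large absolute constant. Note that $2k\delta\le H$. We take $n$ large, depending on $k$ and $\eps$, and use the process $X$ from Lemma \ref{lem:two}.

\medskip\noindent\emph{Conditioning on the lower lines.}
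Let $\cF$ be generated by the lines $X_i$ with $i>k$ and by the values $X_i(s)$ with $i\le k$ and $|s|\ge T$. The variable
\[
R=\max_{m>k,\ x,y\in[0,\eps]}\Big(X_m(0)+X^-[(0,m)\to(x,k+1)]+X[(0,m)\to(y,k+1)]\Big)
\]
is $\cF$-measurable. It is at least $\max_{[-\eps,\eps]}X_{k+1}$. A path may jump from line $k+1$ to line $1$ at its final time, so (\ref{two}) gives $R\le\max_{[0,\eps]^2}S_n$.

Let $\Omega\in\cF$ be the event that
\[
R\le H,\qquad |X_i(\pm T)|\le H\ \text{ for }i\le k,\qquad P\big(X_1(-\eps)\vee X_1(\eps)\le H\,\big|\,\cF\big)\ge\tfrac12.
\]
By Proposition \ref{prop:S}(iv) and Lemma \ref{lem:tail}, we can choose $C_0$ so that for all large $n$,
\[
P\Big(\max_{[0,T]^2}S_n<H,\ X_k(\pm T)>-H\Big)\ge\frac9{10}.
\]
On this event $R\le H$, and $X_1\le H$ on $[-T,T]$. Markov's inequality for the third condition then gives $P(\Omega)\ge7/10$.

Let $\bQ$ be the law of $k$ Brownian bridges $\gamma_1>\dots>\gamma_k$ on $[-T,T]$, conditioned not to collide, with the same endpoints as $X_1,\dots,X_k$. Given $\cF$, the top $k$ lines of $X$ have the law $\bQ$ conditioned on the event
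\[
\mathcal A_*=\{\gamma_k>X_{k+1}\text{ on }[-T,T]\}.
\]
This is the Brownian Gibbs property. Let $\cE$ be an event that depends only on $\gamma|_{[-\eps,\eps]}$ and forces $\gamma_k>H$ on that interval. We claim that
\begin{align}\label{gibbs}
P(\cE\,|\,\cF)\ge\tfrac12\bQ(\cE)\qquad\text{on }\Omega.
\end{align}
To see this, let $\varphi(w,w')$ be the $\bQ$-probability that $\gamma_k(s)>X_{k+1}(s)$ for $\eps\le|s|\le T$, given $\gamma(-\eps)=w$ and $\gamma(\eps)=w'$. By the monotone coupling of nonintersecting bridges \cite[Lemma 2.7]{CH}, the function $\varphi$ is nondecreasing in every coordinate. On $\Omega$ we have
\[
\tfrac12\bQ(\mathcal A_*)\le\bQ\big(\mathcal A_*,\ \gamma_1(\pm\eps)\le H\big)\le\sup_{w_1,w_1'\le H}\varphi(w,w').
\]
Hence $\varphi(\gamma(-\eps),\gamma(\eps))\ge\frac12\bQ(\mathcal A_*)$ on $\cE$. Since $X_{k+1}\le H$ on $[-\eps,\eps]$, the claim follows.

\medskip\noindent\emph{The cost of the pattern.}
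Put $z=\gamma_1(0)+3\delta/2$, and define $\xi^\pm$ on $[0,2k]$ by
\[
\gamma_\ell(\pm\delta^2s)=z+\delta\,\xi^\pm_\ell(s).
\]
Let $\cE$ be the event that $z\in[7H,7H+1]$, that $|\xi^\pm_\ell(0)+3\ell/2|\le\eta/2$ for all $\ell$, and that both $\xi^+$ and $\xi^-$ satisfy (a) and (b). On $\cE$ all $k$ lines take values in $[6H,8H]$ on $[-\eps,\eps]$. Also
\begin{align}\label{vdm}
h(\gamma(\pm\eps))\ge\delta^{k(k-1)/2}\prod_{j<k}j!.
\end{align}

Let $q_\tau(w,w')$ be the Karlin--McGregor transition density of $k$ Brownian motions killed upon collision. The Harish-Chandra--Itzykson--Zuber formula (see \cite{AGZ}) gives
\[
q_\tau(w,w')=\frac{h(w)h(w')}{(2\pi)^{k/2}\tau^{k^2/2}\prod_{j<k}j!}\int e^{-\|\textup{diag}(w)-V\textup{diag}(w')V^*\|^2/2\tau}\,dV.
\]
The integral is with respect to Haar probability measure on the unitary group, and the norm is the Hilbert--Schmidt norm. If $k^{1/3}\le\tau\le4k^{1/3}$ and all coordinates are bounded by $8H$, the exponent is $\mathcal O(k^2)$. In that case
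\begin{align}\label{KM}
q_\tau(w,w')=h(w)h(w')\,k^{-2k^2/3}e^{\mathcal O(k^2)}.
\end{align}

Take as reference measure Lebesgue measure for $\gamma(0)$ times two-sided Wiener measure for the increments. Under $\bQ$, the density of $\gamma|_{[-\eps,\eps]}$ on noncolliding paths is
\[
\frac{q_{T-\eps}(\gamma(-T),\gamma(-\eps))\;q_{T-\eps}(\gamma(\eps),\gamma(T))}{q_{2T}(\gamma(-T),\gamma(T))}.
\]
When we insert (\ref{KM}), the factors $h(\gamma(\pm T))$ cancel. By (\ref{vdm}), on $\Omega$ the density is at least $e^{-Ck^2}k^{k^2/3}\delta^{k(k-1)}$ throughout $\cE$. The allowed values of $\gamma(0)$ have Lebesgue measure $(\eta\delta)^{k-1}$. For each of them, Lemma \ref{lem:pattern} applies independently to $\xi^+$ and $\xi^-$. Together with (\ref{gibbs}), this gives
\begin{align}\label{PE}
P(\Omega\cap\cE)\ge e^{-Ck^2}k^{k^2/3}\delta^{k^2-1}\ge e^{-Ck^2}\left(\frac{\eps}{k^{1/3}}\right)^{\frac{k^2-1}2}.
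\end{align}

\medskip\noindent\emph{The pattern produces disjoint geodesics.}
Work on $\Omega\cap\cE$ and let $x,y\in[0,\eps]$. Each of the top $k$ lines oscillates by at most $2\delta$ on $[-\eps,\eps]$. So a term of (\ref{two}) with $m>k$ is at most $R+4k\delta\le3H$. The term with $m=1$ equals $X_1(-x)+X_1(y)-X_1(0)\ge4H$. Thus only $m\le k$ matters, and (\ref{gapform}) gives
\[
S_n(x_i;x_j)=z+\delta\big(\xi^-_1(2i-1)+\xi^+_1(2j-1)+\Phi(i,j)\big),
\]
where
\[
\Phi(i,j)=\max_{m\le k}\big(-\xi^+_m(0)-G^-_m(2i-1)-G^+_m(2j-1)\big).
\]
Choosing $m=j$ and using (b), we get $\Phi(j,j)\ge j/2+1-5\eta$. The second bound in (b) shows that both $\Phi(j,j+1)$ and $\Phi(j+1,j)$ are at most
\[
\max_m\Big(\frac m2+1-(m-j)^+-(m-j-1)^++\frac\eta2+6\eta\big(2+|m-j|+|m-j-1|\big)\Big).
\]
This maximum is attained at $m=j$ and is less than $j/2+1+19\eta$. Hence for $1\le j<k$,
\begin{align}\label{quad}
S_n(x_j;x_j)+S_n(x_{j+1};x_{j+1})-S_n(x_j;x_{j+1})-S_n(x_{j+1};x_j)\ge\frac\delta4,
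\end{align}
because $\frac12-48\eta>\frac14$.

The inequalities (\ref{quad}) define a closed event. So they hold for $S$ with probability at least the right side of (\ref{PE}). The criterion at the start of the section then gives $N(\eps/2)\ge k$. The same criterion, applied to $S_n$, gives the lower bound in Brownian last passage percolation for all large $n$.
\end{proof}

It remains to construct the pattern. We create cheap places for jumping between lines, arranged in parallel staircases. Small errors would add up along a staircase, so we correct them as we go.

\begin{proof}[Proof of Lemma \ref{lem:pattern}]
Call $(r-1,r]$ the $r$th slot, for $1\le r\le2k$. For $1\le\ell<k$, we say that gap $\ell$ is \emph{open} in slot $r$, with \emph{label} $J$, if $r=2J-\ell$ for an integer $J\ge\ell+1$. By parity, neighboring gaps are never open in the same slot. For a fixed label the openings occupy consecutive slots, and $\ell$ decreases by one from each to the next.

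Let $\mu_{J,\ell}$ be the minimum of $g_\ell$ over the closure of slot $2J-\ell$, and define
\[
e_{J,\ell}=\sum_{\ell'=\ell}^{\min(J,k)-1}\big(\mu_{J,\ell'}-\tfrac12\big),\qquad e_{J,\min(J,k)}=0.
\]
The value $e_{J,\ell+1}$ is known at the start of slot $2J-\ell$.

In each slot we give every line a target. Let $\Lambda$ be the tent function of height one that vanishes at the ends of the slot. If gap $\ell$ is open with label $J$, the target of line $\ell+1$ is
\[
-\tfrac32(\ell+1)+(1+e_{J,\ell+1})\Lambda.
\]
Every other line $i$ has the constant target $-3i/2$. We require each line to be within $\eta$ of its target throughout the slot, and within $\eta/2$ at its right end.

Suppose the requirements have been met so far. If gap $\ell$ is open with label $J$, then $|\mu_{J,\ell}-\frac12+e_{J,\ell+1}|\le2\eta$. In other words,
\begin{align}\label{err}
|e_{J,\ell}|\le2\eta.
\end{align}
In particular the targets have bounded slopes. By the Markov property and the Cameron--Martin formula, the requirements in the next slot have conditional probability at least $c^k$. So they hold in all slots with probability at least $c^{2k^2}$.

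On this event all gaps are at least $\frac12-4\eta$, and (a) holds. Jumping at the minimizers in the openings with label $j$, we get from (\ref{err}) that $G_j(2j-1)\le\frac12(j-1)+2\eta$.

For the last bound in (b), fix $0\le s_{m-1}\le\dots\le s_1\le2j-1$. Call the jump across gap $\ell$ \emph{cheap} if $s_\ell$ lies in a slot where that gap is open, and \emph{costly} otherwise. A costly jump has $g_\ell(s_\ell)\ge\frac32-2\eta$.

Let $J_1,\dots,J_q$ be the labels of the cheap jumps, in order of decreasing $\ell$, and set $J_0=m$ and $J_{q+1}=j$. Let $\nu_0,\dots,\nu_q$ count the costly jumps before, between and after the cheap ones, and let $\nu=\sum_i\nu_i$. We claim that
\begin{align}\label{labels}
J_{i+1}-J_i+\nu_i\ge0,\qquad0\le i\le q.
\end{align}
If $q=0$, the left side equals $j-1$. Otherwise there are three cases.
\begin{itemize}
\item The first cheap jump crosses gap $m-1-\nu_0$, so $J_1\ge m-\nu_0$.
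\item The last one crosses gap $\nu_q+1$ in a slot $r\le2j-1$, so $J_q\le j+\nu_q/2$.
\item For $0<i<q$, the ordering of the slots gives $J_{i+1}-J_i\ge-(\nu_i+1)/2$. This implies (\ref{labels}) because the labels are integers.
\end{itemize}
Summing (\ref{labels}) gives $j-m+\nu\ge0$, so $\nu\ge(m-j)^+$.

A \emph{run} is a maximal block of consecutive cheap jumps with the same label. By (\ref{err}), a run of $L$ jumps contributes at least $L/2-4\eta$ to $\sum_\ell g_\ell(s_\ell)$. Each run after the first begins either after a costly jump or at a strictly positive term in (\ref{labels}). So there are at most $1+\nu+(j-m+\nu)$ runs. Therefore
\begin{align*}
\sum_{\ell<m}g_\ell(s_\ell)&\ge\tfrac12(m-1)+(1-2\eta)\nu-4\eta(1+2\nu+j-m)\\
&\ge\tfrac12(m-1)+(1-10\eta)(m-j)^+-4\eta(1+j-m)\\
&\ge\tfrac12(m-1)+(m-j)^+-6\eta(1+|m-j|).\qedhere
\end{align*}
\end{proof}

\section{Proof of the upper bound in Theorem \ref{thm:main}}

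We will show that $k$ disjoint geodesics force the spread of the top $k$ Airy points to be no larger than a constant times the oscillation of the corresponding lines on $[0,\eps]$. The estimates of Section 2 then apply.

For continuous $f=(f_1,\dots,f_k)$ on $[0,\eps]$, let $\omega(f)$ be the supremum of the absolute value of the total weight over all families of at most $k$ disjoint paths in $f$. The endpoints of the paths are arbitrary. Then $\omega$ is a continuous seminorm that depends only on the increments of $f$. It bounds every increment of a partial sum $f_1+\dots+f_r$. Hence by (\ref{Gamma}),
\begin{align}\label{Gosc}
|\Gamma(f(\eps))-\Gamma(f(0))|\le3\omega(f).
\end{align}
Set $D=k^{3/2}\sqrt\eps$. Since $\eps\le k^{1/3}$, we have $k\eps^2\le D\le k^{5/3}$.

\begin{lemma}\label{lem:osc}
For a standard Brownian motion $\mathbf B$ in $\R^k$ and $r\ge0$,
\[
P\big(\omega(\mathbf B)>(C+r)D\big)\le e^{-r^2k^2/2}.
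\]
\end{lemma}

\begin{proof}
Any single path can be extended to a path from $(0,k)$ to $(\eps,1)$ by following its first line backwards and its last line forwards. So its weight is at most
\[
\mathbf B[(0,k)\to(\eps,1)]+4\max_i\max_{[0,\eps]}|\mathbf B_i|.
\]
The first term is distributed as the top eigenvalue of a $k\times k$ GUE matrix with entries of variance $\eps$. Thus both terms have mean at most $C\sqrt{k\eps}$. Applying this to $\pm\mathbf B$ gives $E\omega(\mathbf B)\le CD$.

The total weight of a fixed disjoint family is a centered Gaussian of variance at most $k\eps=D^2/k^2$. The lemma follows from the Gaussian concentration inequality for suprema.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Consider the top $k$ lines on $[0,\eps]$ of three ensembles: $A^0$ and $A^\eps$ from Proposition \ref{prop:S}, and the ensemble $V$ defined by $\sum_{i\le r}V_i(x)=S(x^r;0^r)$. We have $V(0)=A^0(0)$ and $V(\eps)=A^\eps(0)$. Let
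\[
\omega_*=\max\big(\omega(A^0),\omega(A^\eps),\omega(V)\big).
\]

For $r\le k$ and nondecreasing $\bx,\by\in[0,\eps]^r$, Proposition \ref{prop:S}(i) gives
\[
S(0^r;\by)-S(0^r;0^r)\le S(\bx;\by)-S(\bx;0^r)\le S(\eps^r;\by)-S(\eps^r;0^r).
\]
By part (ii), both outer terms are at most $\omega_*$ in absolute value. By parts (ii) and (iii), so is $S(\bx;0^r)-S(0^r;0^r)$. Thus
\begin{align}\label{close}
\Big|S(\bx;\by)-\sum_{i\le r}A^0_i(0)\Big|\le2\omega_*.
\end{align}

Suppose that $N(\eps/2)\ge k$, and let $\bx,\by\in[0,\eps]^k$ be the endpoints of $k$ disjoint geodesics, in the coordinates of $S$. Let $(\bx',\by')$ belong to the first $\lfloor k/2\rfloor$ geodesics and $(\bx'',\by'')$ to the others. For each of these three families, $S$ equals the sum of the lengths of the geodesics. So
\[
S(\bx';\by')+S(\bx'';\by'')-S(\bx;\by)=0.
\]
Comparing with (\ref{Gamma}) and using (\ref{close}), we get $\Gamma(A^0(0))=\Gamma(V(0))\le6\omega_*$. By (\ref{Gosc}), also $\Gamma(A^\eps(0))\le9\omega_*$. Hence one of the three ensembles, call it $f$, satisfies
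\[
\Gamma(f(0))\le9\omega(f).
\]

Each of the three ensembles acquires the law of $U|_{[0,\eps]}$ when we add the appropriate parabola, $s^2/4$ or $(s-\eps)^2/4$, to all its lines. This leaves $\Gamma$ unchanged and changes $\omega$ by at most $k\eps^2\le D$. Therefore
\begin{align}\label{union}
P(N(\eps/2)\ge k)\le3P\big(\Gamma(U(0))\le9(\omega(U)+D)\big)=3\sum_{j\ge1}P(\cE_j),
\end{align}
where
\[
\cE_j=\big\{\Gamma(U(0))\le9(\omega(U)+D),\ (j-1)D<\omega(U)\le jD\big\}.
\]

On $\cE_j$, both $\Gamma(U(0))$ and $\Gamma(U(\eps))$ are less than $22jD$, by (\ref{Gosc}). We apply Proposition \ref{prop:CS} with
\[
g(x)=e^{-\frac\eps4\sum_ix_i}\,\ind(\Gamma(x)<22jD),\qquad F(f)=\ind(\omega(f)>(j-1)D).
\]
On $\cE_j$, the quantity inside the expectation on the left of (\ref{CS}) equals
\[
\exp\Big(\frac12\int_0^\eps\sum_{i\le k}\Big(U_i(s)-\frac{U_i(0)+U_i(\eps)}2\Big)ds\Big)\ge e^{-\eps jD/2}\ge e^{-jk^2/2}.
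\]
We bound the two factors on the right of (\ref{CS}) by Proposition \ref{prop:crowd} with $\theta=\eps/2$ and by Lemma \ref{lem:osc}. Since $k^{1/3}D\le k^2$, we obtain
\[
P(\cE_j)\le e^{Cjk^2}\left(\frac{22jD}{k^{5/3}}\right)^{k^2-1}e^{-\frac12k^2((j-C)^+)^2}.
\]
The sum over $j$ is at most $e^{Ck^2}(D/k^{5/3})^{k^2-1}$. Finally $D/k^{5/3}=(\eps/k^{1/3})^{1/2}$, so (\ref{union}) gives the upper bound in (\ref{main}).
\end{proof}

\end{document}
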